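# Reducible fibers of arbitrary polynomial maps over rational values

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a finitely generated field of characteristic zero and let $f\in k[x]$ be any nonlinear polynomial. We show that, for all but finitely many $a\in k$, reducibility of $f(X)-a$ comes from a left composition factor of $f$ that is indecomposable, or a quadratic composed with an indecomposable, or of absolutely bounded degree. Each type is needed. This removes the hypotheses on composition factors from a theorem of König and Neftin. We deduce a uniform bound for newly reducible iterates. We also show that exceptions in the Hilbert–Siegel problem over arbitrary number fields have bounded degree.

## 1. Introduction

Throughout, $k$ is a finitely generated field of characteristic $0$. For $f\in k[x]$ of degree at least $2$, put
$$\operatorname{Red}_f=\{a\in k: f(X)-a\text{ is reducible over }k\}.$$
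A *left factor* of $f$ is a polynomial $g\in k[x]$ of degree at least $2$ with $f=g\circ h$ for some $h\in k[x]$. It is *proper* if $\deg h>1$. Up to linear substitutions there are finitely many left factors, and $\operatorname{Red}_g\subseteq\operatorname{Red}_f$ for each. We call a polynomial *special* if over $\bar k$ it has the form $\mu\circ x^n\circ\nu$ or $\mu\circ T_n\circ\nu$, where $\mu,\nu$ are linear and $T_n$ is the Chebyshev polynomial.

### Previous results

König and Neftin [KN] considered $f=f_1\circ\dots\circ f_l$ with every $f_i$ indecomposable, non-special and of degree at least $5$. They proved that $\operatorname{Red}_f\setminus\operatorname{Red}_{f_1}$ is finite if $\deg f_1>20$, and noted that $\deg f_1>10$ suffices over $\mathbb Q$. Using [M] and [GS], they also described $\operatorname{Red}_{f_1}$ for $\deg f_1>20$: up to a finite set it consists of $f_1(k)$ and, in explicitly listed cases, one further value set.

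Later progress concerns *integral* values. Behajaina, König and Neftin [BKN1] solved the Davenport–Lewis–Schinzel problem. They also determined $\operatorname{Red}_f\cap\mathbb Z$ up to a finite set when $f\in\mathbb Q[x]$ has no indecomposable factor of degree $2$ or $4$. König [K] then treated all $f\in\mathbb Q[x]$. He notes that his result is specific to $\mathbb Q$, and that over arbitrary number fields the list of exceptions is conjecturally finite.

These results rest on Siegel's theorem, which restricts attention to rational functions with at most two poles. For rational values one must control all covers of genus at most $1$. To my knowledge, [KN] has remained the strongest general result on rational values for decomposable $f$.

### New results

**Theorem 1.** *There is an absolute constant $n_0$ with the following property. For every $k$ and every $f\in k[x]$ of degree at least $2$, the set $\operatorname{Red}_f$ is the union of a finite set and the sets $\operatorname{Red}_g$, where $g$ runs over the left factors of $f$ of the following types:*

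- *(i) $g$ is indecomposable;*
- *(ii) $g=q\circ u$ with $\deg q=2$ and $u$ indecomposable;*
- *(iii) $\deg g\le n_0$, and $g$ has an indecomposable factor of degree at most $4$.*

Neither (ii) nor (iii) can be omitted, and type (ii) is needed in arbitrarily large degree already over $\mathbb Q$ (§8).

By Ritt's theorem [ZM], the degrees of the indecomposable factors do not depend on the decomposition. Theorem 1 therefore gives the following.

**Corollary 2.** *If all indecomposable factors of $f$ have degree at least $5$, then $\operatorname{Red}_f$ is the union of a finite set and the sets $\operatorname{Red}_g$ for the indecomposable left factors $g$ of $f$.*

Powers and Chebyshev polynomials are allowed here. If they do not occur, the decomposition is essentially unique, and $\operatorname{Red}_f\setminus\operatorname{Red}_{f_1}$ is finite with no further condition on $\deg f_1$.

**Corollary 3.** *There is an absolute constant $m_0$ such that $\operatorname{Red}_{f^{\circ m}}\setminus\operatorname{Red}_{f^{\circ m_0}}$ is finite for all $k$, all nonlinear $f\in k[x]$ and all $m\ge m_0$. If all indecomposable factors of $f$ have degree at least $5$, one may replace $m_0$ by $1$.*

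Following [BKN1, K], call a pair $(f,\varphi)$ of rational functions *minimally reducible* if $f(X)=\varphi(Y)$ is reducible over $k$, but becomes irreducible when either function is replaced by a proper left factor.

**Theorem 4.** *Let $k$ be any number field, with ring of integers $O_k$, and let $f\in k[x]$ be nonlinear.*

- *(a) All but finitely many $a\in\operatorname{Red}_f\cap O_k$ lie in $g(k)$ for an indecomposable left factor $g$, or in $\operatorname{Red}_g$ for a left factor $g$ of degree at most $n_0$.*
- *(b) Suppose $(f,\varphi)$ is minimally reducible, $\varphi$ has at most two poles over $\bar k$, and $\deg f>n_0$. Then $\varphi=f\circ\mu$ with $\deg\mu=1$.*

Part (b) bounds the degrees of the polynomials in the conjectural list of [K].

The constant $n_0$ comes from a compactness argument. I do not compute it or list the polynomials of types (ii) and (iii) that contribute. Corollary 2 does not depend on $n_0$. The classification of finite simple groups enters through the Feit–Müller list recalled below.

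The method is to bound genera by fixed point ratios, as in Guralnick–Thompson [GT]. We apply it directly to the action on subsets of roots.

## 2. The geometric statement

### Monodromy and blocks

Let $f\in\mathbb C[x]$ have degree $n\geq 2$, and let $G$ be its monodromy group, acting on the roots of $f(X)-t$. Write $\operatorname{ind}y$ for the degree of a permutation $y$ minus its number of cycles. The branch cycles $\sigma_1,\dots,\sigma_r\neq1$ at the finite critical values generate $G$. Their product $c=\sigma_1\cdots\sigma_r$ is an $n$-cycle, and
$$\sum_i\operatorname{ind}\sigma_i=n-1.\tag{1}$$
The polynomial $f$ is special exactly when $r=1$, or $r=2$ and both $\sigma_i$ are involutions. See [ZM] for this and for the next paragraph.

A system of blocks of size $b$ must consist of the orbits of $c_b:=c^{n/b}$. We call these the *$b$-blocks*. The set $\Lambda$ of block sizes is closed under gcd and lcm. Each $b\in\Lambda$ corresponds to a decomposition $f=g\circ v$ with $\deg v=b$. The group $G$ acts on the $b$-blocks as the monodromy group of $g$, with kernel $K_b\ni c_b$. The group $G^\Delta$ induced on a $b$-block $\Delta$ by its stabilizer is the monodromy group of $v$.

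**The Feit–Müller list** [M]. The monodromy group of an indecomposable complex polynomial is $C_p$ or $D_p$ of prime degree $p$, or $S_4$, or $A_\ell$ or $S_\ell$ of degree $\ell\ge5$, or one of the following. The last column gives a point stabilizer $L_0$ of the socle $L$.

| Degree | Group | $L_0$ |
|---|---|---|
| 6 | $\mathrm{PGL}_2(5)$ | $5{:}2$ |
| 7 | $\mathrm{PSL}_3(2)$ | $S_4$ |
| 8 | $\mathrm{PGL}_2(7)$ | $7{:}3$ |
| 9 | $\mathrm{P\Gamma L}_2(8)$ | $2^3{:}7$ |
| 10 | $\mathrm{P\Gamma L}_2(9)$ | $3^2{:}4$ |
| 11 | $\mathrm{PSL}_2(11)$, $M_{11}$ | $A_5$, $M_{10}$ |
| 13 | $\mathrm{PSL}_3(3)$ | $3^2{:}\mathrm{GL}_2(3)$ |
| 15 | $\mathrm{PSL}_4(2)$ | $2^3{:}\mathrm{GL}_3(2)$ |
| 21 | $\mathrm{P\Gamma L}_3(4)$ | $2^4{:}A_5$ |
| 23 | $M_{23}$ | $M_{22}$ |
| 31 | $\mathrm{PSL}_5(2)$ | $2^4{:}\mathrm{GL}_4(2)$ |

In every nonsolvable case $L$ is simple and $2$-transitive, the quotient by $L$ is solvable, and the Schur multiplier of $L$ is a $\{2,3\}$-group. For these and other standard facts about the listed groups, see [Atlas].

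### Genus

Let $\Omega$ be a transitive $G$-set. Let $\operatorname{fpr}(y)$ be the proportion of points of $\Omega$ fixed by $y$, and put
$$\rho(y)=1-\frac{\#\{\text{cycles of }y\text{ on }\Omega\}}{|\Omega|}=1-\operatorname*{avg}_{z\in\langle y\rangle}\operatorname{fpr}(z),\qquad \eta=1-\rho(c).$$
By Riemann–Hurwitz, the cover attached to $\Omega$ has genus at most $1$ if and only if
$$\sum_{i=1}^r\rho(\sigma_i)\le1+\eta.\tag{2}$$
The number $\rho(y)$ is also the average over $\omega\in\Omega$ of $1-1/\ell_\omega$, where $\ell_\omega$ is the length of the cycle through $\omega$. Hence
$$\rho(y)\ge\tfrac12(1-\operatorname{fpr}(y))+\tfrac16(1-\operatorname{fpr}(y^2)).\tag{3}$$

### The setting

Say that a set $S$ *splits* $B$ if $\emptyset\ne S\cap B\ne B$. Sections 4–7 assume the following.

> **(H)** The polynomial $f$ is decomposable and not special. Some $d\in\Lambda$, $d>1$, divides every element of $\Lambda\setminus\{1\}$. The set $\Omega$ is the $G$-orbit of a set of roots that splits every $d$-block.

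Write $f=g\circ u$ with $\deg u=d$. Put $m=n/d$ and $K=K_d$, and let $U$ be the monodromy group of the indecomposable polynomial $u$. Orbits of normal subgroups are blocks, and blocks of $G^\Delta$ are blocks of $G$. So (H) implies:

> **(N)** The orbits of a nontrivial normal subgroup of $G$, or of $G^\Delta$ for a block $\Delta$, are unions of $d$-blocks.

**Theorem 5.** *Assume (H), and suppose that $\Omega$ has genus at most $1$.*

- *(a) If $d\ge5$, then $|\Omega|\ge d^2$, and either $m=2$ or $n\le24$.*
- *(b) If $d\le4$, then $n$ is bounded by an absolute constant.*

Fix $n_0\ge31$ at least as large as the constant in (b).

## 3. Deduction of the main results

Embed $k$ in $\mathbb C$ and put $\hat G=\operatorname{Gal}(f(X)-t/k(t))$, so that $G\trianglelefteq\hat G$. There is at most one block system of each size. Hence all block systems are $\hat G$-invariant and come from decompositions over $k$ (see [FM]).

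**Proposition 6.** *Let $D\le\hat G$ be intransitive on the roots, but transitive on the set of $b$-blocks for every $b\in\Lambda\setminus\{1\}$. Suppose that the cover attached to $G/(D\cap G)$ has genus at most $1$. Then $f$ is of type (i), (ii) or (iii).*

*If moreover this cover has at most two points over $\infty$ and $n>n_0$, then $f$ is indecomposable and $D$ fixes a root.*

The first two steps of the proof are known; compare [BKN1, §2].

*Proof.* Let $S$ be an orbit of $D$ and put $\Omega=G\cdot S$. Since $D\cap G$ stabilizes $S$, the cover attached to $\Omega$ is a subcover of the given one. Suppose first that $f$ is decomposable.

*Step 1: blocks.* For $1<b\in\Lambda$, the set $S$ meets all $b$-blocks in equally many points. So it splits each of them, and $n/b$ divides $|S|$. Two distinct minimal elements of $\Lambda\setminus\{1\}$ under divisibility would be coprime, which would force $n\mid |S|$. Thus $d$ exists as in (H).

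*Step 2: special polynomials.* Suppose that $f$ is special. Then every divisor of $n$ lies in $\Lambda$, so $n=p^j$ with $p$ prime and $j\ge2$. Also $\langle c\rangle$ is characteristic in $G$, so $D\le\mathrm{AGL}_1(\mathbb Z/n)$.

If $p$ is odd, transitivity modulo $p$ gives an element $x\mapsto\alpha x+\beta$ of $D$ with $\alpha\equiv1\pmod p$ and $p\nmid\beta$. If $p=2$ and $n\ge8$, transitivity modulo $4$ gives one with $\alpha\equiv1\pmod4$ and $4\nmid\beta$. In both cases $v_p(1+\alpha+\dots+\alpha^{i-1})=v_p(i)$, so the orbit of $0$ under this element is $\beta\,\mathbb Z/n$. This contains a whole $p$-block, contrary to Step 1. Hence $n=4$, which is type (ii).

*Step 3.* If $f$ is not special, then (H) holds and Theorem 5 gives type (ii) or (iii). Here we use that a decomposable polynomial of degree at most $24$ has an indecomposable factor of degree at most $4$.

For the last assertion, $c$ has at most two cycles on $\Omega$, so $|\Omega|\le2n$. If $f$ were decomposable, then $n>n_0$ would force $n=2d$, $d\geq 5$ and $|\Omega|\ge d^2>2n$. So $f$ is indecomposable of degree greater than $31$. If $G\ge A_n$, then $\binom n{|S|}\le2n$, so $|S|\in\{1,n-1\}$ and $D$ fixes a root. Otherwise $n$ is prime and $D$ is an intransitive subgroup of $\mathrm{AGL}_1(n)$, so again $D$ fixes a root. ∎

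*Proof of Theorem 1.* Let $\operatorname{New}_f$ be the set of $a\in\operatorname{Red}_f$ that lie in no $\operatorname{Red}_g$ with $g$ a proper left factor. Then $\operatorname{Red}_f$ is the union of the sets $\operatorname{New}_g$ over all left factors $g$. It suffices to show that $f$ has one of the three types whenever $\operatorname{New}_f$ is infinite.

Let $a$ be a non-critical value and let $D\le\hat G$ be a decomposition group at $t=a$. The orbits of $D$ on roots and on blocks give the factorizations of $f(X)-a$ and of the polynomials $g(X)-a$. The fixed field of $D$ is the function field of a geometrically irreducible curve with a $k$-point over $a$ (see [KN, §2]).

If $\operatorname{New}_f$ is infinite, one group $D$ occurs for infinitely many $a\in\operatorname{New}_f$. By Faltings' theorem for finitely generated fields [FW], its curve has genus at most $1$. Now apply Proposition 6. ∎

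*Proof of Theorem 4.* (a) Let $g$ be a left factor of degree greater than $n_0$. Suppose $D$ occurs as a decomposition group for infinitely many $a\in\operatorname{New}_g\cap O_k$. By Siegel's theorem, its curve has genus $0$ and at most two points over $\infty$. By Proposition 6, $g$ is indecomposable and these $a$ lie in $g(k)$.

(b) Put $t=\varphi(y)$ and $D=\operatorname{Gal}(f(X)-t/k(y))\le\hat G$. The fixed field of $D$ lies in $k(y)$, so minimal reducibility gives all the hypotheses of Proposition 6. Hence $\varphi=f\circ\mu$ for some $\mu\in k(x)$. Since $f(X)=f(Y)$ is reducible, minimality forces $\deg\mu=1$. ∎

*Proof of Corollary 3.* A left factor $g$ of $f^{\circ m}$ of one of the three types has $l\le m_0:=\lceil\log_2n_0\rceil$ indecomposable factors. The numbers $\gcd(\deg g,(\deg f)^i)$, for $0\le i\le m$, increase strictly from $1$ until they reach $\deg g$. By the lattice property of $\Lambda$, those greater than $1$ are the degrees of a chain of left factors of $g$. So $\deg g$ divides $(\deg f)^l$, and $g$ is a left factor of $f^{\circ l}$. Apply Theorem 1. In the situation of Corollary 2 one has $l=1$. ∎

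## 4. Theorem 5(a) when $U$ is nonsolvable

Let $L$ be the socle of $U$. For results closely related to the next lemma, see [KNR] and [BKN2].

**Lemma 7.** *The group $K$ contains $L^m$.*

*Proof.* The group $K$ induces a nontrivial normal subgroup of $U$ on each $d$-block. So the last term $R$ of its derived series is a subdirect product in $L^m$. It is therefore a direct product of diagonal copies of $L$ with disjoint supports. These supports are blocks of $G$, each consisting of $h$ of the $d$-blocks. We must show that $h=1$.

Equality of stabilizers in $R$ is a $G$-invariant equivalence relation on the roots. Two points of one $d$-block are inequivalent, as $L$ is $2$-transitive. By (H), distinct roots therefore have distinct stabilizers in $R$. Consequently, the $h$ blocks in a support $\Delta$ are pairwise non-isomorphic $L$-sets, and $L$ has trivial centralizer in $\operatorname{Sym}(\Delta)$.

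These $L$-sets are twists of one another by automorphisms of $L$. If $h>1$, the list shows that $h=2$ and that $(L,d)$ is one of
$$(A_6,6),\ (\mathrm{PSL}_3(2),7),\ (\mathrm{PSL}_2(11),11),\ (\mathrm{PSL}_3(3),13),\ (\mathrm{PSL}_4(2),15),\ (\mathrm{PSL}_3(4),21),\ (\mathrm{PSL}_5(2),31).$$
Then $c_{2d}$ induces an automorphism of $L$ of order $2d$. None of these groups has such an automorphism [Atlas]. ∎

**Lemma 8.** *Let $\Omega'$ be the $G$-set of the $d^m$ sets that meet each $d$-block in exactly one point. Then $|\Omega'|\le|\Omega|$, and the genus of $\Omega'$ is at most that of $\Omega$.*

*Proof.* Consider the $G$-map $\mathbb Q[\Omega']\to\mathbb Q[\Omega]$ that sends a set to the sum of the members of $\Omega$ containing it. An $L^m$-orbit in $\Omega$ is a product $\prod_BO_B$, where $O_B$ is an $L$-orbit of nonempty proper subsets of $B$. After projection to this orbit, our map is the tensor product of the incidence maps $\mathbb Q[B]\to\mathbb Q[O_B]$.

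By $2$-transitivity, the Gram matrix of each incidence map has constant diagonal entry $\alpha$ and constant off-diagonal entry $\beta$, with $\alpha>\beta\ge0$. So all these maps are injective, and $\mathbb Q[\Omega]\cong\mathbb Q[\Omega']\oplus V$ with $V^G=0$.

Scott's inequality [Sc] gives $\operatorname{codim}V^c+\sum_i\operatorname{codim}V^{\sigma_i}\ge2\dim V$. By Riemann–Hurwitz, this is the asserted inequality of genera. ∎

In particular $|\Omega|\ge d^2$. Now assume $m\ge3$ and $n\ge25$. Thus $d\ge9$ if $m=3$, and $d\ge7$ if $m=4$. **In the rest of this section, $\operatorname{fpr}$, $\rho$ and $\eta$ refer to $\Omega'$.** We show that (2) fails.

### Three estimates

Let $\bar y$ be the permutation of the $d$-blocks induced by $y$. For a block $B$ fixed by $y$, let $\phi_B(y)$ be the proportion of its points that are fixed. A fixed member of $\Omega'$ is determined by one point for each cycle of $\bar y$, so
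$$\operatorname{fpr}(y)\le d^{-\operatorname{ind}\bar y}\prod_{yB=B}\phi_B(y).\tag{4}$$

Put $\beta=\sum_{1\ne z\in\langle\bar c\rangle}d^{-\operatorname{ind}z}$. This equals $2d^{-2}$ for $m=3$ and $d^{-2}+2d^{-3}$ for $m=4$. For $m\ge5$ it is at most $(m-1)d^{-\lceil m/2\rceil}$. In all cases $\beta d\le\frac14$.

A power of $c$ with a fixed point on $\Omega'$ has order prime to $d$. Such powers form a subgroup that embeds in $\langle\bar c\rangle$. Therefore
$$\eta\le(1+\beta)/n\le1.05/n\le0.042.\tag{5}$$

Finally, let $\psi(x)=\frac12(1-\exp(-2x))$ for $x\geq 0$. This function is increasing, concave and subadditive, and $\psi(x)\ge x-x^2$. We claim that
$$\rho(y)\ge\psi(\operatorname{ind}(y)/d)\qquad(y\in K),\tag{6}$$
where the index is taken on the roots.

To see this, assume $y\neq 1$ and put $x=\operatorname{ind}(y)/d$. For $z\in\langle y\rangle$, let $X(z)$ be the number of roots moved by $z$, divided by $d$. Then $X$ has average $x$, and $0\le X(z)\le X(y)\le2x$. By (4) and concavity,
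$$1-\operatorname{fpr}(z)\ge1-\exp(-X(z))\ge X(z)\psi(x)/x.$$
Averaging gives (6).

We now distinguish four cases, relabelling the $\sigma_i$ as convenient.

### Case 1: at least three $\bar\sigma_i$ are nontrivial

By (3) and (4), $\sum\rho(\sigma_i)\ge\frac65>1+\eta$.

### Case 2: exactly two are nontrivial, and $\bar\sigma_2$ has order at least 3

The indices of $\bar\sigma_1$ and $\bar\sigma_2$ add up to $m-1$, so $m\ge4$. The nontrivial even permutation $\bar\sigma_2^2$ has index at least $2$. By (3) and (4),
$$\rho(\sigma_1)+\rho(\sigma_2)\ge\tfrac76-\tfrac12\left(d^{-1}+d^{-(m-2)}\right)-\tfrac16d^{-2}.$$
This exceeds $1.08$ for $m=4$, $d\ge7$, and is at least $1.056$ for $m\ge5$. Both bounds exceed $1+\eta$.

### Case 3: exactly two are nontrivial, and both are involutions

Call them $\bar\sigma_1,\bar\sigma_2$, and put
$$I=\operatorname{ind}\sigma_1^2+\operatorname{ind}\sigma_2^2+2\sum_{i\ge3}\operatorname{ind}\sigma_i.$$
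This integer is even, and it is positive because $f$ is not special.

For $i=1,2$, let $\theta_i$ be the average of $\operatorname{fpr}$ over the odd powers of $\sigma_i$. Then $2\rho(\sigma_i)=1-\theta_i+\rho(\sigma_i^2)$. By (5), (6) and subadditivity, it suffices to prove
$$d\,\psi(I/d)>d(\theta_1+\theta_2)+2.1/m.\tag{7}$$

If $m\ge5$, both $\bar\sigma_i$ have index at least $2$. The right side of (7) is then at most $2/d+0.42\le0.82$. The left side is at least $2-4/d\ge1.2$.

Now let $m\in\{3,4\}$, so that $d\ge7$. Let $F_i$ be the average number of roots fixed by the odd powers of $\sigma_i$. Then $2\operatorname{ind}\sigma_i=n+\operatorname{ind}\sigma_i^2-F_i$, so (1) gives $F_1+F_2=I+2$.

If $\bar\sigma_i$ is a transposition, then $\theta_i\le\min(1/d,F_i/d^2)$ by (4). Otherwise $\theta_i\le d^{-2}$, and this happens for at most one $i$. So the right side of (7) is at most $\min(2,(I+3)/7)+0.7$, while the left side is at least $7\psi(I/7)$.

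For $I=2$, $I=4$ and $I\ge6$, the right side is at most $1.42$, $1.7$ and $2.7$ respectively. The left side exceeds $1.52$, $2.38$ and $2.86$ respectively. This proves (7).

### Case 4: only $\bar\sigma_1$ is nontrivial

Then $\bar\sigma_1$ is an $m$-cycle, and $\sigma_1^m$ has the same cycle type on every block. Let $\tau$ be its restriction to one block $B$, and let $s$ be the number of cycles of $\tau$. By (1), the other $\sigma_i$ have total index $s-1$. Since $f$ is not special, $2\le s\le d$.

Put $\kappa=d\operatorname{avg}_{z\in\langle\tau\rangle}\phi_B(z)^m$, so that $\kappa\le s$. By (4), $1-\rho(\sigma_1)\le(\kappa+\beta d)/n$. By (5), it suffices to prove
$$\sum_{i\ge2}\rho(\sigma_i)>(\kappa+1.3)/n.\tag{8}$$

Suppose $s\ge3$. By (6), it is enough that $\psi((s-1)/d)>(s+1.3)/n$. By concavity we need only check $s=3$ and $s=d$. For $s=3$ we have $d\psi(2/d)\ge2-4/d>4.3/m$, using $d\ge9$ when $m=3$. For $s=d$ we have
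$$\psi(1-1/d)\ge\psi(0.8)>0.39>\tfrac13+\tfrac{1.3}{25}.$$

Suppose $s=2$. The only other branch cycle is a transposition, so the left side of (8) is $1/d\ge3/n$. Let $a,b$ be the cycle lengths of $\tau$. Up to linear changes $u=x^a(x-1)^b$, so indecomposability gives $\gcd(a,b)=1$. Hence $\tau$ has $d+2$ orbits on $B\times B$, and $\kappa\le(d+2)/d\le1.4$. Again (8) holds.

This proves Theorem 5(a) for nonsolvable $U$. ∎

## 5. Components when $U$ is solvable

From now on $U$ is solvable. Thus $d=p$ is prime, or $d=4$, $U=S_4$ and we put $p=2$. By (N), the Fitting subgroup of $G$ is $O_p(G)$.

A *component* is a quasisimple subnormal subgroup. We use the following standard facts [A, §31]. Distinct components commute. A component either lies in a given normal subgroup or centralizes it. The group $F^*(G)$, generated by the components and the Fitting subgroup, contains its own centralizer.

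**Lemma 9.** *The orders of the components of $G$, and the number of their conjugacy classes, are absolutely bounded. The components in one class have disjoint supports, these supports form a block system, and each component is transitive on its support. If $p\ge5$, there are no components.*

*Proof.* Let $E_1$ be generated by one class of components, and let $b'$ be the size of its orbits. Choose $b\in\Lambda$ maximal among the proper divisors of $b'$. The components of $E_1$ do not lie in $K_b$, so they centralize $c_b$.

Let $\Delta$ be a $b'$-block, and let $W$ be the primitive group induced on the $b$-blocks inside $\Delta$. It belongs to the Feit–Müller list. The image of $E_1$ in $W$ is nontrivial, perfect and normal. So $W$ is nonsolvable and this image is its socle $L$. Since $U$ is solvable, $b>1$, and hence $p\mid b$.

Exactly one component $Q$ of $E_1$ maps onto $L$. The others fix every $b$-block in $\Delta$ and centralize $c_b$. Being perfect, they act trivially on $\Delta$. This proves the statement on supports. Two different classes cannot have the same $b'$, since they commute and would both induce $L$.

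Let $Q_0$ be the stabilizer in $Q$ of a $b$-block $\Delta_0\subset\Delta$. It is transitive on $\Delta_0$ and centralizes $c_b$, so it induces $C_b$ there. Also $Q_0/Z(Q)=L_0$.

If $L=A_\ell$ with $\ell>31$, then $Q_0$ is $A_{\ell-1}$ or its nonsplit double cover. Both are perfect, a contradiction. So there are finitely many possibilities for $Q$, and hence for $b'\le|Q|$.

Suppose $p\ge5$. As $Z(Q)$ is a $\{2,3\}$-group, $L_0$ has a quotient $C_p$. By the table, $W=\mathrm{P\Gamma L}_2(8)$, $Q=\mathrm{PSL}_2(8)$ and $b=p=7$. The stabilizer of $\Delta_0$ in $G$ normalizes $Q$ and maps onto the point stabilizer $\mathrm{A\Gamma L}_1(8)$ of $W$. It therefore induces an automorphism of order $3$ on $Q_0/[Q_0,Q_0]\cong C_7$. This is impossible, since it acts on $\Delta_0$ through $U\le D_7$. ∎

We shall also use the following observation. If an abelian normal subgroup $A$ acts freely on $\Omega$, then the fixed points of $y$ in any $A$-orbit form at most one $C_A(y)$-orbit. Hence
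$$\operatorname{fpr}(y)\le|A:C_A(y)|^{-1}=|[A,y]|^{-1}.\tag{9}$$

## 6. Theorem 5(a) when $U$ is solvable

Here $d=p\ge5$. Write $f=g_0\circ v$ with $v$ special of the largest possible degree $e$. Every divisor of $e$ lies in $\Lambda$, so $e$ is a power of $p$. Also $e<n$.

The group induced on an $e$-block is $C_e$ or $D_e$. Let $A$ consist of the elements of $K_e$ that act on every $e$-block as a rotation, that is, as a power of $c_e$. It is an abelian normal subgroup of $G$ containing $c_e$. Each nontrivial element of $A$ has a power that acts as a $p$-cycle on some $p$-block. So $A$ acts freely on $\Omega$.

**Lemma 10.** $C_G(A)=A$.

*Proof.* Put $H=C_G(A)$, so that $H\cap K_e=A$. Suppose $H\ne A$. By Lemma 9, $F^*(H)=O_p(H)=:P$. Since $C_H(P)\le P$, we have $P>A$. So the orbits of $P$ are blocks of some size $b>e$.

Take a minimal block $\Delta$ that properly contains an $e$-block and lies in a $b$-block. The stabilizer of $\Delta$ in $P$ is transitive on $\Delta$. So the primitive group $W$ induced on the $e$-blocks in $\Delta$ has a nontrivial normal $p$-subgroup. Thus $|\Delta|=pe$ and $W=C_p$ or $D_p$. We show that the right factor $v'$ of degree $pe$ is special, contrary to the choice of $e$.

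Each $a\in A$ acts on a whole $P$-orbit as a single power of $c_e$. Indeed, some $ac_e^{-i}$ fixes a point of that orbit and commutes with $P$. Hence $\gamma=c_{pe}$ lies in $H$.

Let $M$ consist of the elements of $H\cap K_{pe}$ that permute the $e$-blocks in each $pe$-block by a rotation. Then $\gamma\in M\trianglelefteq G$, and $M/A$ is elementary abelian.

Now restrict everything to $\Delta$. The group $Z=A^\Delta=\langle\gamma^p\rangle$ is normal in $G^\Delta$ and central in $M^\Delta$, and $M^\Delta/Z$ is elementary abelian. As $p$ is odd, the $p$-th power map on $M^\Delta$ is a homomorphism.

The group $G^\Delta$ is generated by $\gamma$ and the stabilizer of an $e$-block. So each $\sigma\in G^\Delta$ acts on $Z$ by a sign $\epsilon$. It also acts on the rotation subgroup of $W$ by a sign $\epsilon'$. Write $\sigma\gamma\sigma^{-1}=\gamma^{\epsilon'}x$. Then $x\in M^\Delta$ fixes each $e$-block and acts on it as a rotation. Taking $p$-th powers gives $\gamma^{p\epsilon}=\gamma^{p\epsilon'}x^p$. Since $\gamma^p$ generates the rotations of an $e$-block, $\epsilon\equiv\epsilon'\pmod p$. Thus $\epsilon=\epsilon'$.

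Suppose $W=D_p$. Two branch cycles of $v'$ map to reflections in $W$. Each fixes exactly one $e$-block and acts on it as a reflection. So each has exactly one fixed point, and has index at least $(pe-1)/2$, with equality only for an involution. By (1) for $v'$, they are involutions and there are no other branch cycles. So $v'$ is special.

Suppose $W=C_p$. Some branch cycle of $v'$ is $\sigma=\gamma^ix$, where $p\nmid i$ and $x$ fixes each $e$-block. As the two signs agree, $x$ lies in the group $(\mathbb Z/e)^p$ of blockwise rotations. We regard this group as a $\mathbb Z[\gamma]$-module.

We have $[x,\gamma]\in M^\Delta$ and $[x,\gamma,\gamma]\in Z$, so $(\gamma-1)^3x=0$. Since $1+\gamma+\dots+\gamma^{p-1}\equiv(\gamma-1)^{p-1}\pmod p$, the element
$$\gamma^{-ip}\sigma^p=(1+\gamma+\dots+\gamma^{p-1})x$$
lies in $p(\mathbb Z/e)^p$. So $\sigma^p$ is a full cycle on each $e$-block, and $\sigma$ is a $pe$-cycle. By (1), $v'$ is again special. ∎

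Since $c\notin A$, Lemma 10 gives $A\ne\langle c_e\rangle$. Hence $|\Omega|\ge|A|\ge p^2$. By Lemma 10, (9) and freeness of $A$, every $y\ne1$ satisfies
$$\operatorname{fpr}(y)\le1/p,\qquad\rho(y)\ge(1-1/\operatorname{ord}y)(1-1/p).\tag{10}$$
We need two refinements.

**(R1)** *If $y$ acts as a reflection on each of two distinct $e$-blocks, then $|[A,y]|\ge p^2$.*

The groups $[A,y]$ and $A$ have the same restriction to the union of these blocks. If this restriction has order $p$, then $A$ has the same kernel on both blocks. Having the same kernel is a $G$-invariant relation on $e$-blocks. It then defines blocks of a size $b>e$ on each of which every element of $A$ acts as a power of $c_e$. So $c_b$ centralizes $A$, contradicting Lemma 10.

**(R2)** *If $p=5$ and $y$ has order $3$ or $6$, then $|[A,y]|\ge25$.*

By coprime action, $A=C_A(y)\times[A,y]$. If $|[A,y]|\le5$, then $y^4$ centralizes $A$, contradicting Lemma 10.

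Now assume $n\ge25$. We show that (2) fails. A power of $c$ of order divisible by $p$ has no fixed point on $\Omega$. So
$$\eta\le\frac1n\Big(1+\frac{n/p-1}p\Big)=\frac1{p^2}+\frac{1-1/p}n.$$
Thus $\eta\le0.072$ if $p=5$, and $\eta<0.061$ if $p\ge7$.

If $r\ge3$, then $\sum\rho(\sigma_i)\ge\frac65$ by (10). So let $r=2$. After linear changes, $v=x^e$ or $v=T_e$.

Let $\xi$ be a finite critical value of $v$, let $\ell$ be the ramification index of $g_0$ at $\xi$, and let $\sigma$ be the branch cycle of $f$ over $g_0(\xi)$. Then $\sigma$ has a corresponding $\ell$-cycle on the $e$-blocks. On each of these $\ell$ blocks, $\sigma^\ell$ acts as a branch cycle of $v$ over $\xi$.

If $v=x^e$, this action is an $e$-cycle. So $\sigma^j$ can fix a member of $\Omega$ only if $e\mid j$. Hence $\rho(\sigma)\ge\frac45$, and the sum is at least $\frac65$.

If $v=T_e$, then $\xi=\pm2$ and the action is a reflection. So $2\ell$ divides the order of $\sigma$. If both $\sigma_i$ have order at least $3$, one has order at least $4$, and the sum is at least $\frac45(\frac23+\frac34)>1.13$.

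We may therefore assume that $\sigma_1$ is an involution. As $f$ is not special, $\sigma_2$ has order $o\ge3$. If both $2$ and $-2$ lie over the critical value belonging to $\sigma_1$, then (R1) applies to $\sigma_1$. This is necessarily so when $o$ is odd. The cases are as follows.

- **$o$ odd, $p\ge7$.** The sum is at least $\frac{24}{49}+\frac47=\frac{52}{49}>1.061$.
- **$o$ odd, $p=5$.** We have $\rho(\sigma_2)\ge\frac{16}{25}$, by (R2) for $o=3$ and by (10) otherwise. The sum is at least $\frac{28}{25}$.
- **$o$ even, $p\ge7$.** The sum is at least $\frac67\cdot\frac54>1.07$.
- **$o\ge6$ even, $p=5$.** We have $\rho(\sigma_2)\ge0.7$, by (R2) for $o=6$ and by (10) otherwise. The sum is at least $1.1$.

It remains to treat $o=4$, $p=5$. We claim that $|[A,\sigma_i]|\ge25$ for some $i$. We may assume that one of $\pm2$ lies over the critical value belonging to $\sigma_2$. Then $\ell\in\{1,2\}$.

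If $\ell=2$, apply (R1) to $\sigma_2^2$. If $\ell=1$ and $|[A,\sigma_2]|=5$, then $[A,\sigma_2]$ is faithful on the reflected block, so $\sigma_2$ inverts it. Then $\sigma_2^2$ centralizes $A=C_A(\sigma_2)\times[A,\sigma_2]$, a contradiction. This proves the claim, and the sum is at least
$$\min\Big(\tfrac{12}{25}+\tfrac35,\ \ \tfrac25+\tfrac14\big(2\cdot\tfrac{24}{25}+\tfrac45\big)\Big)=1.08.$$

In every case the sum exceeds $1+\eta$. This completes the proof of Theorem 5(a). ∎

## 7. Theorem 5(b)

Now $d\le4$ and $p\in\{2,3\}$.

### A uniform gap

First we recall a known fact (compare [BKN1, §2]).

> **(E)** In a permutation group containing a full cycle, a nontrivial elementary abelian normal $p$-subgroup has orbits of size $p$, or of size $4$ with $p=2$.

Indeed, an orbit of size $p^a$ yields an element of order $p^a$ in $\mathrm{AGL}_a(p)\le\mathrm{GL}_{a+1}(p)$. This requires $p^{a-1}<a+1$.

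By Thompson's critical subgroup theorem [Go, Theorem 5.3.11], $O_p(G)$ has a characteristic subgroup $J$ such that $J/Z(J)$ is elementary abelian and $C_{O_p(G)}(J)=Z(J)$. Let $E$ be the product of the components of $G$. In this section, put
$$A=Z(J),\qquad M=JE.$$
The normal subgroup $C_G(M)$ has no components, and its Fitting subgroup lies in $A$, which it centralizes. Hence
$$C_G(M)=A.\tag{11}$$

The group $[J,J]$ is central in $J$ and has exponent dividing $p$. So $x\mapsto x^{p^2}$ is a homomorphism $J\to A$. Let $J_0$ be its kernel. Then $|J:A|\le|J_0|$.

Write $A[j]$ for the $j$-torsion of $A$. The series $1\le A[p]\le A[p^2]\le J_0$ is normal in $G$ and has elementary abelian factors. Applying (E) to the successive actions on blocks shows that the orbits of $J_0$ have size at most $64$. The orbit size of a product of normal subgroups is the lcm of their orbit sizes. So by Lemma 9, the orbits of $J_0E$ have size at most an absolute constant $b_0$.

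**Lemma 11.** *Put $\delta=2^{-b_0-1}$. Then $\operatorname{fpr}(y)\le1-\delta$ for all $1\neq y\in G$.*

*Proof.* First let $y\in J_0E$, and choose an orbit $\Delta$ of $J_0E$ on which $y$ is nontrivial. The map $S\mapsto S\cap\Delta$ sends each orbit of the stabilizer of $\Delta$ on $\Omega$ onto a $G^\Delta$-orbit of subsets of $\Delta$, with fibers of equal size. By (N), $G^\Delta$ is faithful on the latter orbit, which has at most $2^{b_0}$ members. So $y$ moves a proportion at least $2^{-b_0}$ of $\Omega$.

If $y\in A$, then a nontrivial power of $y$ lies in $J_0$. If $y\notin A$, then by (11) some commutator $[y,x]$ is a nontrivial element of $E$ or of $J$. This commutator has a nontrivial power in $J_0E$. Taking powers does not increase the number of moved points, and $[y,x]$ moves at most twice as many points as $y$. The lemma follows. ∎

### Elements with many fixed points

Suppose that Theorem 5(b) is false. Then there is a sequence of examples with fixed $d\le4$ and $n\to\infty$. Below, "bounded" means bounded along this sequence.

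**Lemma 12.** *After passing to a subsequence, the following holds. For all fixed $\varepsilon>0$ and $h,j\ge1$, in all sufficiently late terms $c^j$ is not a product $y_1\cdots y_h$ with every $\operatorname{fpr}(y_i)\ge\varepsilon$.*

*Proof.* Let $V$ be the regular elementary abelian normal subgroup of $U$. Let $N\trianglelefteq G$ consist of the elements of $K$ that act on every $d$-block through $V$. It contains $c_p$, so it induces $V$ on each block. By Lemma 9, after passing to a subsequence we are in one of three cases.

*Case 1: there is a class of $\nu$ components, with $\nu\to\infty$.*

These components have disjoint supports, and each is transitive on its support. So every orbit of their product on $\Omega$ is a product of $\nu$ sets, each of size at least $2$.

Suppose that $y$ moves $w$ of the supports. A member of $\Omega$ fixed by $y$ is determined by its intersection with one support from each cycle of $y$. Hence $\operatorname{fpr}(y)\le2^{-w/2}$. So $y_1\cdots y_h$ moves boundedly many supports. But $c^j$ moves all of them once $\nu>j$.

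*Case 2: $|N|\to\infty$.*

Put $N^*=\operatorname{Hom}(N,\mathbb F_p)$. For a $d$-block $B$, let $N_B^*$ consist of the functionals that factor through the action on $B$. These subspaces have dimension at most $2$ and span $N^*$. Each is an irreducible $K$-module. For $d=4$ this holds because $K$ induces on $B$ a normal subgroup of $S_4$ containing a $4$-cycle, hence all of $S_4$.

Let $\operatorname{fpr}(y)\ge\varepsilon$. Choose an $N$-orbit in which $y$ fixes a proportion at least $\varepsilon$ of the points, and a fixed point $S$ in it. Then
$$N_0=\{x\in N:y\text{ fixes }xS\}=\{x\in N:x^{-1}\,yxy^{-1}\text{ fixes }S\}$$
is a subgroup of index at most $1/\varepsilon$.

Since $S$ splits $B$, some nonzero $\lambda_B\in N_B^*$ vanishes on the stabilizer of $S$ in $N$. The functional $\lambda'_B(x)=\lambda_B(yxy^{-1})$ is a nonzero element of $N^*_{y^{-1}B}$, and $\lambda_B-\lambda_B'$ vanishes on $N_0$.

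So these differences take at most $1/\varepsilon$ values, each lying in a $K$-submodule of dimension at most $4$. They generate a $K$-submodule $Y$ of dimension at most $4/\varepsilon$. By irreducibility,
$$N_B^*+Y=N_{y^{-1}B}^*+Y\quad\text{for every }B.$$

If $c^j=y_1\cdots y_h$, add the submodules obtained from the $y_i$. The same identity then holds for $c^j$, with $\dim Y\le4h/\varepsilon$. Since $c^j$ has at most $j$ orbits on the blocks, $\dim N^*\le4h/\varepsilon+2j$. This fails in all late terms.

*Case 3: $|N|$ and $|E|$ are bounded.*

We first show that $|J_0|$ is bounded. Put $V_0=Z(J_0)[p]$. If its orbits are the $d$-blocks, then $V_0\le N$. Otherwise, by (E) and (N), $d=2$ and $V_0$ induces a regular Klein four-group on each $4$-block. In that case $x\mapsto[x,c_4]$ is an endomorphism of $V_0$ whose kernel and image lie in $N$. In either case $|V_0|\le|N|^2$.

Choose boundedly many orbits of $J_0$ on whose union $V_0$ is faithful. Every nontrivial normal subgroup of $J_0$ meets $V_0$ nontrivially, so $J_0$ is faithful on this union too. Hence $|J_0|$ is bounded. It follows that $|M:A|$ and the rank of $A$ are bounded.

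Next we show that $A$ acts freely on $\Omega$ in all late terms. By (11), $n\le|G|\le|A|\,|\operatorname{Aut}M|$. So $|A|$, and hence the exponent of $A$, tends to infinity. The orbits of $A$ are blocks of $p$-power size, so the $p$-part of $n$ tends to infinity.

Since $c$ acts on $A[p]$ with bounded order, $c_{p^2}$ eventually centralizes $A[p]$. By (E), $A[p]$ then centralizes a full cycle on each of its orbits, so it induces a cyclic group there. Its orbits therefore have size $p$, and $d=p$. Every nontrivial element of $A[p]$ is thus a $p$-cycle on some $d$-block. So $A$ acts freely on $\Omega$.

Now let $H=\langle y_1,\dots,y_h\rangle$ with every $\operatorname{fpr}(y_i)\ge\varepsilon$. By (9), $A_0=C_A(H)$ has index at most $\varepsilon^{-h}$ in $A$. By (11), $H/(H\cap A)$ embeds in the group of automorphisms of $M$ that are trivial on the central subgroup $A_0$. That group has order at most
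$$|\operatorname{Aut}(M/A_0)|\cdot|\operatorname{Hom}(M/A_0,A_0)|.$$
This is bounded, because $|M:A_0|$ and the rank of $A_0$ are bounded.

So the center of $H$ has bounded index, and by Schur's theorem $[H,H]$ has bounded order. Each $y_i$ has a fixed point, so $\langle y_i\rangle\cap A=1$ and $y_i$ has bounded order. Hence $|H|$ is bounded. But $c^j$ has order at least $n/j$, so $c^j\notin H$ in all late terms. ∎

### Conclusion

By Lemma 11 and (3), each $\rho(\sigma_i)\ge\delta/2$. So (2) bounds $r$, and we may assume that $r$ is constant.

Let $\Phi$ be the free group on $x_1,\dots,x_r$. By a diagonal argument, we may assume that $\operatorname{fpr}(w(\sigma_1,\dots,\sigma_r))$ converges for every $w\in\Phi$. The words with positive limit form a set closed under conjugation and inversion. Let $\Phi_0\trianglelefteq\Phi$ be the subgroup they generate.

By Lemma 12, $x_1\cdots x_r$ has infinite order in $\Phi/\Phi_0$. In particular $\operatorname{fpr}(c^j)\to0$ for every $j\ge1$, so $\eta\to0$. Thus (2) gives
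$$\limsup\sum_i\rho(\sigma_i)\le1.\tag{12}$$

Let $o_i\in\{1,2,\dots,\infty\}$ be the order of $x_i$ in $\Phi/\Phi_0$. This group is infinite, so either some $o_i=\infty$ or at least two $o_i$ exceed $1$. Hence
$$\sum_i(1-1/o_i)\ge1.\tag{13}$$

Fix $\ell\geq 1$ with $x_i^\ell\notin\Phi_0$. The proportion of points of $\Omega$ in $\sigma_i$-cycles of length $\ell$ tends to $0$. Therefore $\liminf\rho(\sigma_i)\ge1-1/o_i$.

For each finite $o_i$, we may assume that $\sigma_i^{o_i}=1$ holds in all terms or in none. In the second case, Lemma 11 shows that a proportion at least $\delta$ of the points lie in cycles of length different from $o_i$. In the limit these cycles have length at least $2o_i$, so
$$\liminf\rho(\sigma_i)\ge1-\frac1{o_i}+\frac\delta{2o_i}.$$
This contradicts (12) and (13).

So $\sigma_i^{o_i}=1$ whenever $o_i$ is finite, and equality holds in (13). Since $\sigma_i\ne1$, every $o_i\ge2$. Thus either $r=1$, or $r=2$ and both $\sigma_i$ are involutions. Then $f$ is special, contrary to (H). This proves Theorem 5(b), and with it all the results of §1. ∎

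## 8. Types (ii) and (iii) are needed

Let $k=\mathbb Q$, and recall the set $\operatorname{New}_f$ from §3.

**Type (ii), in every even degree at least 6.** Let $d\ge3$, $u=x^{d-1}(x-1)$ and $f=u^2$. We use the rational curve $u(X)=-u(Y)$; curves of this kind were studied by Avanzi and Zannier [AZ].

The monodromy group of $u$ is transitive and contains a $(d-1)$-cycle, so $u$ is indecomposable. Hence $\Lambda\subseteq\{1,2,d,2d\}$. A quadratic right factor would give a symmetry $x\mapsto\beta-x$ of $f$. It would have to fix both zeros $0$ and $1$, since their multiplicities differ, and this is impossible. So $x^2$ is the only proper left factor of $f$, up to linear substitution.

For rational $s$ with $|s|<2$, let $\lambda$ satisfy $\lambda+\lambda^{-1}=s$. For all but finitely many such $s$ we may put
$$\xi=\frac{1+\lambda^{d-1}}{1+\lambda^d}.$$
Then $\bar\xi=\lambda\xi$ and $u(\bar\xi)=-u(\xi)$. So $a=u(\xi)^2$ is rational, and it takes infinitely many negative values. For these values $X^2-a$ is irreducible, while $f(X)-a$ has the quadratic root $\xi$. Thus $\operatorname{New}_f$ is infinite. By Theorem 4, this has no analogue for integral values in large degree.

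**Type (iii).** Let $f=x^6+x^2$. Its only proper left factor, up to linear substitution, is $x^3+x$. So $f$ is of neither type (i) nor type (ii). With $w=(4s^4-1)/(4s)$, we have
$$f(X)-w^2=(X^3+2s^2X)^2-(2sX^2+w)^2.$$
The cubic $X^3+X-w^2$ is irreducible over $\mathbb Q(s)$, since a root would have a pole of order $2/3$ at $s=0$. By Hilbert's irreducibility theorem, $\operatorname{New}_f$ is infinite.
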